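\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\arabic{section}\alph{subsection}}
\renewcommand{\subsection}[1]{\par\medskip\noindent\refstepcounter{subsection}{\bf (\thesubsection) #1.}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{properties}[theorem]{Properties}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
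\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\ev}{\mathit{ev}}
\newcommand{\ch}{\mathit{ch}}
\newcommand{\Td}{\mathit{Td}}
\newcommand{\gr}{\mathit{gr}}
\newcommand{\im}{\mathit{im}}

\begin{document}
\title[Normal form for the quantum connection]{A normal form for the quantum connection\\ at its irregular singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pomerleano and Seidel bounded the monodromy at $\infty$ of the quantum connection of a monotone symplectic manifold in terms of quantum multiplication by the first Chern class. We determine that monodromy exactly: its nilpotent part is the associated graded of quantum multiplication, for a canonical rational filtration. This follows from a normal form for the connection, of the kind found by M.~Saito for isolated singularities. The proof uses a truncated $p$-adic Frobenius structure, which we derive from the integrality of $K$-theoretic Gromov-Witten invariants.
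\end{abstract}

\maketitle

\section{Introduction}
This paper is about the formal structure of the quantum connection at $q = \infty$. Section \ref{subsec:setup} records what was known, ending with a one-sided bound for the monodromy due to Pomerleano and Seidel. In Section \ref{subsec:new}, we replace that bound by an equality. Section \ref{subsec:frobenius} states the $p$-adic property of Gromov-Witten invariants on which the proof rests.

\subsection{The setup\label{subsec:setup}}
Take a closed symplectic manifold $M$ of dimension $2n$, with $[\omega_M] = c_1(M)$. Throughout, $H$ stands for either the even or the odd part of $H^*(M;\bC)$; we keep that letter when changing coefficients. Let $\mu$ be the endomorphism which multiplies classes of degree $2j$ or $2j+1$ by $j$, and write $H_j$ for its eigenspaces. Let $K(q) = c_1(M) \ast_q \cdot$ be small quantum multiplication, where a curve of Chern number $d$ has weight $q^d$. Set $K = K(1)$, and denote the generalized eigenspaces of $K$ by $H^\lambda$. For degree reasons, $K(q) = q^{1-\mu} K q^{\mu}$. The quantum connection $\nabla_{\partial_q} = \partial_q + q^{-1}K(q)$ therefore satisfies
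\begin{equation} \label{eq:connection}
q^{\mu}\, \nabla_{\partial_q}\, q^{-\mu} = \partial_q + K - q^{-1}\mu.
\end{equation}

\begin{theorem} \cite{chen} \label{th:chen}
Over $\bC((q^{-1}))$, the quantum connection is isomorphic to $\bigoplus_\lambda (\partial_q + \lambda I + q^{-1}A_\lambda)$, where $A_\lambda$ is a constant matrix of size $\dim H^\lambda$, with rational eigenvalues.
\end{theorem}

For manifolds with a smooth anticanonical divisor, this goes back to \cite{ps23}. The invariant content of $A_\lambda$ is the conjugacy class of $\exp(2\pi i A_\lambda)$. Pomerleano and Seidel used quantum Steenrod operations to constrain it.

\begin{theorem} \cite[Theorem 1.4]{ps26} \label{th:ps}
The nilpotent part of $A_\lambda$ is a limit of matrices conjugate to $(K - \lambda I)|H^\lambda$.
\end{theorem}

This leaves open which limit occurs. Both extremes are possible, even for a single Jordan block of size $n$; see Example \ref{th:example}.

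\subsection{New results\label{subsec:new}}
Our main theorem says that $\mu$ can be traded for a rational grading which is adapted to $K$.

\begin{theorem} (Proved in Section \ref{sec:normal-form}) \label{th:main}
There is a diagonalizable endomorphism $S$ of $H$, with rational eigenvalues and preserving each $H^\lambda$, such that the following holds.

(i) A formal change of basis of the form $I + O(q^{-1})$ transforms \eqref{eq:connection} into
\begin{equation}
\partial_q + K - q^{-1}S.
\end{equation}

(ii) Grade $H^\lambda$ by the eigenvalues of $S$. Then
\begin{equation} \label{eq:n-lambda}
K|H^\lambda = \lambda I + N_\lambda + (\text{terms of degree $>1$}), \quad \text{where $N_\lambda$ has degree $1$.}
\end{equation}

(iii) An open interval of length $1$ which contains the integer $j$ contains at most $\dim H_j$ eigenvalues of $S|H^\lambda$, counted with multiplicity. In particular, all eigenvalues lie in $[0,n]$.
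\end{theorem}

While $S$ depends on choices, the filtration $V^\alpha H^\lambda = \{S \geq \alpha\}$ does not. It is induced by the Kashiwara-Malgrange filtration, which measures the order of growth of a section as $q \rightarrow \infty$; see \eqref{eq:canonical}. Thus $N_\lambda$ is the map $\gr_V^\alpha H^\lambda \rightarrow \gr_V^{\alpha+1}H^\lambda$ induced by quantum multiplication with $c_1(M) - \lambda$.

\begin{corollary} (Proved in Section \ref{sec:normal-form}) \label{th:exact}
In Theorem \ref{th:chen}, one can take $A_\lambda = (\lceil S \rceil - S)|H^\lambda + N_\lambda$. In particular, the nilpotent part of $A_\lambda$ is conjugate to $\gr_V\big((K - \lambda I)|H^\lambda\big)$.
\end{corollary}

This contains Theorem \ref{th:ps}, because $N_\lambda = \lim_{\tau \rightarrow 0^+} \tau^{-1} \tau^S (K-\lambda I) \tau^{-S}$ on $H^\lambda$, and nilpotent conjugacy classes are invariant under scaling. Combined with Theorem \ref{th:main}(iii), it also gives bounds in the opposite direction.

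\begin{corollary} (Proved in Section \ref{sec:normal-form}) \label{th:bounds}
(i) Suppose that $K|H^\lambda$ has a Jordan block of size $k$. Then $k \leq n+1$. If the differences between the eigenvalues of $A_\lambda$ lie in $\frac1m \bZ$, then $A_\lambda$ has a Jordan block of size at least $k/(m(n+1-k)+1)$.

(ii) The Jordan blocks of $A_\lambda$ have size $\leq n+1$, and size $\leq n$ if the eigenvalue is not an integer.
\end{corollary}

Part (ii) was obtained in \cite[Theorem 1.2.4]{ps23} in the presence of a smooth anticanonical divisor.

\begin{example} \label{th:example}
Let $M \subset \bC P^{n+l}$ be a complete intersection of degrees $d_1,\dots,d_l \geq 2$, with $\sum_i (d_i-1) = n \geq 3$. Consider only classes restricted from projective space, and take $\lambda = -\prod_i d_i!$. List the fractions $j/d_i$, $0<j<d_i$, as $a_1 \leq \cdots \leq a_n$. By \cite{givental}, the operator $\nabla = q(\nabla_{\partial_q} - \lambda)$ satisfies
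\[
\textstyle \nabla^{n+1} 1 = \big(\prod_i d_i^{d_i}\big)\, q\, (\nabla+a_1) \cdots (\nabla + a_n) 1.
\]
Hence $K|H^\lambda$ is one Jordan block of size $n$. Using the sections $q^{-k}(\nabla+a_1)\cdots(\nabla+a_k)1$, one finds that $S|H^\lambda$ has eigenvalues $a_k + k-1$. The block sizes of $N_\lambda$ are therefore the multiplicities in the list $(a_k)$. For a hypersurface $N_\lambda = 0$, whereas for an intersection of quadrics $N_\lambda$ is a single block.
\end{example}

\begin{remark}
Our statements are modelled on results about an isolated singularity $W$, which are proved by mixed Hodge theory. Varchenko \cite{varchenko81} showed that the logarithm of the unipotent part of the monodromy has the same Jordan form as the $V$-graded multiplication by $W$ on the Jacobian ring. Corollary \ref{th:exact} is the counterpart of that theorem, and Theorem \ref{th:ps} the counterpart of its unfiltered consequence (compare \cite[Remark 1.6]{ps26}). Parts (i) and (ii) of Theorem \ref{th:main} correspond to M.~Saito's structure theorem for the Brieskorn lattice \cite{saito89}. Part (iii) corresponds to the semicontinuity of the spectrum \cite{varchenko83}.
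\end{remark}

\subsection{A truncated Frobenius structure\label{subsec:frobenius}}
The role of Hodge theory is taken over by the following statement.

\begin{proposition} (Proved in Section \ref{subsec:proof-frobenius}) \label{th:frobenius}
Fix an integer $C>0$. For every sufficiently large prime $p$, there is an invertible endomorphism $\Phi_p$ of $H$, with coefficients in $\bZ_{(p)}[q]/q^{Cp}$, such that
\begin{equation} \label{eq:frobenius}
\big(q\partial_q + K(q)\big) \circ \Phi_p = \Phi_p \circ \big(q\partial_q + K(q')\big), \qquad q' = q^p/(p-1)!.
\end{equation}
\end{proposition}

Bai, Pomerleano and Seidel \cite{bps} conjectured that the quantum connection has an overconvergent Frobenius structure, and proved that for toric Fano varieties and Grassmannians. Proposition \ref{th:frobenius} is a finite order relative of their conjecture; it makes no claim about overconvergence. We prove it by comparing the expansions of a $K$-theoretic two-point function at $1$ and at a $p$-th root of unity. For projective varieties, such expansions were described by Givental and Tonita \cite{gt}, and we adapt part of their analysis. Roots of unity in quantum $K$-theory have been related to Frobenius structures before, for quiver varieties \cite{ks}. Unlike \cite{ps26}, we need virtual fundamental classes, since multiply covered spheres are the source of \eqref{eq:frobenius}.

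{\em Structure of the paper.} All the geometry is in Section \ref{sec:geometry}, which proves Proposition \ref{th:frobenius}. Sections \ref{sec:strictness}--\ref{sec:normal-form} are about differential equations. Their only inputs from symplectic topology are that Proposition and Theorem \ref{th:chen}.

\section{Stable maps with symmetry\label{sec:geometry}}
This section studies Kawasaki's index formula on spaces of two-pointed stable maps. The central computation (Lemma \ref{th:covers}) expresses the contribution of $p$-fold covers through invariants of the quotient curves. Homology of moduli spaces means the dual of \v{C}ech cohomology, and dimensions are complex.

\subsection{Virtual classes}
For $d \geq 1$, let $\cM_d$ be the compact space of genus zero stable pseudo-holomorphic maps $f: (\Sigma,x_1,x_2) \rightarrow M$ of Chern number $d$. It has evaluation maps $\ev_k$, and cotangent lines $\cL_k$ with Chern classes $\psi_k$. The components of $\Sigma$ which connect $x_1$ to $x_2$ form the {\em chain}. The connected pieces of the remainder are the {\em branches}.

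Let $\fB_d$ be the smooth Artin stack of two-pointed genus zero nodal curves whose components carry nonnegative integer weights with sum $d$, those of weight zero being stable. By monotonicity, recording Chern numbers gives a map $\cM_d \rightarrow \fB_d$. For $0<i<d$, at most one node of the chain has total weight $i$ on the side of $x_1$. Curves with such a node form a smooth divisor $\Delta_i \cong \fB_i \times \fB_{d-i}$; we write $\iota_i$ for the inclusion of its preimage in any of our spaces. Its conormal bundle is $\cL' \otimes \cL''$, where $\cL'$ and $\cL''$ are the cotangent lines at the node on the sides of $x_1$ and $x_2$, with Chern classes $\psi'$ and $\psi''$. The virtual tangent bundle is
\begin{equation}
T_d = T\fB_d + R\pi_* f^*TM, \qquad \mathrm{rank}(T_d) = n+d-1,
\end{equation}
where $\pi$ is the universal curve, and $R\pi_*$ denotes the index bundle.

Let $\cI_d$ be the space of stable maps in $\cM_d$ together with an automorphism $g$. A virtual bundle on $\cI_d$ splits into eigenbundles for $g$. We use the additive class $\ch_g$ and the multiplicative class $\Td_g$. Their values on a line with eigenvalue $\chi$ and Chern class $x$ are
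\begin{equation}
\ch_g = \chi e^x, \qquad \Td_g = \begin{cases} x/(1-e^{-x}) & \chi = 1, \\ 1/(1-\chi^{-1}e^{-x}) & \chi \neq 1. \end{cases}
\end{equation}
For a root of unity $\zeta$, let $\cI_d^\zeta \subset \cI_d$ be the open and closed subset where $g$ acts on $\cL_1$ by $\zeta^{-1}$, and trivially on all $\cO(\Delta_i)$. In other words, $g$ rotates each component of the chain by $\zeta$.

Suppose that an automorphism rotates some component with order $m>1$. That component, together with everything attached at its non-fixed points, has Chern number a multiple of $m$, which is positive by stability. Hence the action of $g$ on $\cL_1$ has order $\leq d$, and $\cI_d^\zeta$ is empty unless the order of $\zeta$ divides $d$.

Now let $\zeta$ have prime order $p>d$. On $\cI_{pd}^\zeta$, each branch appears in $p$ copies. It therefore has Chern number $<p$, and no automorphism of order $p$. So we can write $g = g_0h$, where both factors are powers of $g$, the first has order $p$, and the second has order prime to $p$ and fixes the chain pointwise. Dividing $\Sigma$ by $g_0$ gives a map
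\begin{equation} \label{eq:quotient}
\cI_{pd}^\zeta \longrightarrow \cI_d^1.
\end{equation}
One recovers $\Sigma$ as the cyclic cover branched at $x_1$, $x_2$ and the nodes of the chain. Thus, on stacks of domains with automorphisms, \eqref{eq:quotient} is a $\bZ/p$-gerbe over the stack of $p$-th roots of the divisors $\Delta_i$. That map of stacks is proper of degree $1/p$, is logarithmically \'etale with respect to the $\Delta_i$, and pulls back $\psi_1$ to $p\psi_1$.

\begin{properties} \label{th:properties}
(i) $\cI_d$ has a rational virtual class $[\cI_d]$, whose dimension is the (locally constant) rank of the $g$-invariant part of $T_d$. Its $g = 1$ part $[\cM_d]$ satisfies
\[
\textstyle K(q)x = c_1(M)x + \sum_d d\,q^d\, \ev_{1*}([\cM_d] \cap \ev_2^*x).
\]

(ii) For $y \in K^0(M \times M)$ and $m \geq 0$,
\[
\textstyle \int_{[\cI_d]} \Td_g(T_d)\, \ch_g(\cL_1)^m\, (\ev_1,\ev_2)^*\ch(y) \in \bZ.
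\]

(iii) The preimage of $\Delta_i$ is $\cI_i \times_M \cI_{d-i}$. Where $g$ acts nontrivially on $\cO(\Delta_i)$, this is open and closed in $\cI_d$, and $[\cI_d] = [\cI_i] \times_M [\cI_{d-i}]$. Where $g$ acts trivially, the Gysin pullback satisfies $\iota_i^![\cI_d] = [\cI_i] \times_M [\cI_{d-i}]$.

(iv) The map \eqref{eq:quotient} sends $[\cI^\zeta_{pd}]$ to $\frac1p [\cI^1_d]$.

(v) Up to homotopy, the family of Cauchy-Riemann operators on $f^*TM$ is pulled back from an algebraic family of bundles, parametrized by a stack which is smooth over $\fB_d$.
\end{properties}

\begin{proof}
For a Fano variety, one can use the classes of \cite{bf}, relative to the stack of domains with a finite order automorphism. Then (ii) is the virtual Kawasaki formula \cite{tonita}, while (iii) and (iv) are instances of base change.

In general, we use the global Kuranishi charts of \cite[Section 6]{ams21} and \cite[Section 4]{ams23}, whose construction is as follows. Write $\fB_d = B/\mathit{PGL}(d+1)$, where $B$ is the smooth variety of two-pointed stable maps of degree $d$ to $\bC P^d$ which do not lie in a hyperplane. Choose a sufficiently large finite-dimensional $\mathit{PU}(d+1)$-representation $E$ of inhomogeneous terms, supported away from nodes and marked points. Near the unperturbed solutions, the solutions of the perturbed equations form a manifold $Y$. It comes with an equivariant, fibrewise smooth, topological submersion $Y \rightarrow B$, whose vertical tangent bundle is $R\pi_*f^*TM + E$. One sets the inhomogeneous term to zero, and imposes a Lie algebra valued equation which reduces the structure group from $\mathit{PGL}$ to $\mathit{PU}$. After stabilization, $Y$ has a compatible equivariant smooth structure. This presents $\cM_d$ as the zero set of a section of an obstruction bundle over a smooth orbifold, with $T_d$ as stable complex structure on the difference of the tangent and obstruction bundles.

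Define $[\cI_d]$ by the localized Euler class of the $g$-invariant part of the obstruction bundle, on the inertia orbifold. For a generic almost complex structure, monotonicity ensures that only simple regular spheres with smooth domain contribute to two-point invariants. The formula in (i) is then the divisor axiom. The number in (ii) is the index of the orbifold Dirac operator, twisted by $\cL_1^m$, by $y$, and by the compactly supported pullback of the $K$-theory Thom class of the obstruction bundle. This is Kawasaki's theorem \cite{kawasaki}.

For (iii) and (iv), note that the recipe of perturbing by $E$ and taking the localized Euler class applies over any equivariant holomorphic family of domains. The outcome does not depend on $E$, since two choices can be compared through their direct sum. It commutes with holomorphic base change, since $Y \rightarrow B$ is a submersion. The reduction to a maximal compact subgroup is a contractible choice. Hence the class does not depend on how the stack of domains is presented: to compare two presentations, pass to curves equipped with both kinds of framings. The fixed locus $Y^g \rightarrow B^g$ is an instance of this recipe, for $g$-invariant maps and perturbations $E^g$. To get (iii), apply base change to $\Delta_i$, and use the sum of perturbation spaces for the two halves. To get (iv), note that $g_0$ acts freely on the support of the inhomogeneous terms, so invariant solutions are the same as solutions on $\Sigma/g_0$. Therefore $[\cI_{pd}^\zeta]$ is the base change of $[\cI^1_d]$ along a proper map of degree $1/p$.

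For (v), deform the operators to their complex linear parts, so that $f^*TM$ becomes a continuous family of holomorphic bundles. After twisting with a high power of a relatively ample line bundle, these are generated by sections and have no $H^1$. They are then classified by a continuous map to the stack of unobstructed holomorphic maps from our domains to a Grassmannian, modulo the linear group. (The idea is taken from \cite[Appendix B]{coates}.)
\end{proof}

\begin{lemma} \label{th:dimension}
Where $g \neq 1$, the dimension of $[\cI_d]$ is less than $n+d-1$.
\end{lemma}

\begin{proof}
The invariant part of $R\pi_*f^*TM$ has rank $n + \bar{d}$, where $\bar{d} < d$ is the Chern number of $\Sigma/g \rightarrow M$. It remains to show that the invariant part of $T\fB_d$ has rank $\leq -1$. This concerns only the domain, so we may assume that all nodes which can be smoothed equivariantly have been smoothed. Suppose that $\Sigma/g$ has $c$ components, and $b$ branch points which are neither nodes nor marked points. The rank is then $2 + 2(c-1) + b - 3c = b-c$. The stabilizer of a component fixes the special point leading towards $x_1$, so each component contributes at most $1$ to $b$. Those in the chain contribute $0$. Hence $b \leq c-1$.
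\end{proof}

\subsection{Lattices}
We use a fragment of Givental's formalism (compare \cite{cg}). Split $H((z))[[q]]$ into nonnegative and negative powers of $z$, with projections $[\cdot]_{\pm}$. Call a sequence of classes $\Omega_d \in H_{\mathrm{even}}(\cM_d;\bC)$ {\em multiplicative} if $\iota_i^!\Omega_d = \Omega_i \times_M \Omega_{d-i}$. For $x = x(z) \in H[[z,q]]$, set
\begin{equation}
W_\Omega x = \sum_{d \geq 1} q^d\, \ev_{1*}\Big( \Omega_d \cap \frac{\ev_2^*\,x(\psi_2)}{-z-\psi_1} \Big), \qquad
\cT(\Omega) = \{ x + W_\Omega x\}.
\end{equation}
To $\rho(z) \in H^{\mathrm{even}}(M;\bC)[[z]]$, associate the cohomology class
\begin{equation} \label{eq:delta}
\delta\rho = \ev_1^*\rho(\psi_1) - \ev_2^*\rho(-\psi_2) + \sum_i \iota_{i*} \frac{\rho(\psi'') - \rho(-\psi')}{-\psi'-\psi''},
\end{equation}
where the last term uses evaluation at the node. The operation $\delta$ preserves degrees, if $|z| = 2$.

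\begin{lemma} \label{th:lattice}
Let $\Omega$ be multiplicative.

(i) $\Omega \cap e^{\delta\rho}$ is multiplicative, and $\cT(\Omega \cap e^{\delta\rho}) = e^{\rho(-z)}\cT(\Omega)$.

(ii) $\cT(\Omega)$ is invariant under $z$, and under $c_1(M) - zq\partial_q$.
\end{lemma}

\begin{proof}
For an operator $D$ preserving $H[[z,q]]$, consider the expression
\begin{equation} \label{eq:riccati}
[DW_\Omega x]_- - W_\Omega Dx - W_\Omega [DW_\Omega x]_+.
\end{equation}
It describes the infinitesimal change of the graph $\cT(\Omega)$ under $D$. In particular, it vanishes if and only if $D$ preserves $\cT(\Omega)$.

(i) The normal bundle of $\Delta_i$ has Chern class $-\psi'-\psi''$, so $\iota_i^*\delta\rho$ is the sum of the classes $\delta\rho$ of the two factors. Hence $\Omega^\tau = \Omega \cap e^{\tau\delta\rho}$ is multiplicative. For $D = \rho(-z)$, the three terms of \eqref{eq:riccati} are obtained by inserting the three terms of \eqref{eq:delta} into $W_\Omega$. For the last one, this uses multiplicativity, together with the fact that $[\rho(-z)/(-z-\psi)]_+ = (\rho(-z)-\rho(\psi))/(-z-\psi)$. So $\cT(\Omega^\tau)$ and $e^{\tau\rho(-z)}\cT(\Omega)$ obey the same differential equation in $\tau$, which determines them order by order in $q$.

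(ii) For $D = -z$, and for $D = c_1(M) - zq\partial_q$ with $q$-independent $x$, the expression \eqref{eq:riccati} corresponds to inserting
\[
\textstyle \psi_1 + \psi_2 - \sum_i \Delta_i, \quad \text{respectively} \quad
\ev_1^*c_1(M) + d\psi_1 - \ev_2^*c_1(M) - \sum_i (d-i)\Delta_i.
\]
Both classes vanish. These are the divisor relations of \cite[Theorem 1]{lp}, which apply by Property \ref{th:properties}(v). The case of general $x$ follows from invariance under $z$ and $q$.
\end{proof}

So $\cT(\Omega)$ is a free $\bC[[z,q]]$-module. Any elements of it which reduce to a basis of $H$ at $q = 0$ form a basis.

\subsection{The $K$-theoretic two-point function}
Introduce a variable $w$. For $x \in H$, define
\begin{equation} \label{eq:z}
Z(q,w)x = x + \sum_{d \geq 1} q^d\, \ev_{1*}\Big( [\cI_d] \cap \frac{\Td_g(T_d - \ev_2^*TM)\, \ev_2^*x}{1 - w\,\ch_g(\cL_1)} \Big).
\end{equation}
The $q^d$-coefficient is a rational function of $w$, whose poles are roots of unity of order $\leq d$. Consider the virtual bundle
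\begin{equation}
\textstyle \Theta_d = T_d - \ev_2^*TM + 1 - \sum_i (\cO(\Delta_i) - 1).
\end{equation}
Since $\iota_i^*T_d = T_i + T_{d-i} - TM + \iota_i^*\cO(\Delta_i)$, with $TM$ taken at the node, we have $\iota_i^*\Theta_d = \Theta_i + \Theta_{d-i}$. Let $\Omega_d^\zeta$ be the pushforward of $[\cI_d^\zeta] \cap \Td_g(\Theta_d)$ to $\cM_d$. This is multiplicative, by Property \ref{th:properties}(iii).

\begin{lemma} \label{th:expansion}
The Laurent expansion of $Z(q,w)x$ at $w = \zeta e^z$ lies in $\cT(\Omega^\zeta)$.
\end{lemma}

\begin{proof}
Poles at $z = 0$ come from the locus where $\ch_g(\cL_1) = \zeta^{-1}e^{\psi_1}$. There, the denominator in \eqref{eq:z} contributes the polar part $1/(-z-\psi_1)$. The Todd class in the numerator equals $\Td_g(\Theta_d) \prod_i \tau_i$, where $\tau_i = \Td_g(\cO(\Delta_i))$. Let $\chi_i$ be the function which is $1$ where $g$ acts trivially on $\cO(\Delta_i)$, and $0$ elsewhere. We have
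\begin{equation} \label{eq:telescope}
\textstyle \prod_i \tau_i = \prod_i \chi_i + \sum_i \chi_1 \cdots \chi_{i-1} (\tau_i - \chi_i)\, \tau_{i+1} \cdots \tau_{d-1}.
\end{equation}
The first term contributes $W_{\Omega^\zeta}x$. By Property \ref{th:properties}(iii), $[\cI_d] \cap (\tau_i - \chi_i)$ is the pushforward of $[\cI_i] \times_M [\cI_{d-i}]$ capped with
\begin{equation} \label{eq:propagator}
\frac{1}{1 - \ch_g(\cL')\ch_g(\cL'')} + \frac{\chi_i}{\psi'+\psi''}.
\end{equation}
In the $i$-th summand of \eqref{eq:telescope}, the first half of the curve lies in $\cI_i^\zeta$, so $\ch_g(\cL') = \zeta e^{\psi'}$. Hence \eqref{eq:propagator} is the value at $z = \psi'$ of $[1/(1-w\,\ch_g(\cL''))]_+$. The remaining factors on the second half reproduce the numerator in \eqref{eq:z}. These summands therefore add up to $W_{\Omega^\zeta}[Zx - x]_+$. Altogether, $[Zx]_- = W_{\Omega^\zeta}[Zx]_+$.
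\end{proof}

Let $\Omega^1_{d,e}$ be the part of $\Omega^1_d$ in dimension $n+d-1-e$. By Lemma \ref{th:dimension}, only $e \geq 0$ occur, and $\Omega^1_{d,0} = [\cM_d]$. Raising $g$ to a power which is coprime to all orders of automorphisms permutes the parts of $\cI^1_d$, preserving virtual classes. This shows that $\Omega^1_d$ is Galois invariant, hence rational. Set
\begin{equation}
L_e(q)x = \delta_{e,0}\,x + \sum_{d \geq 1} q^d\, \ev_{1*}\Big( \Omega^1_{d,e} \cap \frac{\ev_2^*x}{1-\psi_1} \Big).
\end{equation}
Then $L = L_0$ is the usual fundamental solution of the quantum differential equation:
\begin{equation} \label{eq:qde}
(q\partial_q + c_1(M)) \circ L(q) = L(q) \circ (q\partial_q + K(q)).
\end{equation}
Indeed, this is Lemma \ref{th:lattice}(ii) for $\Omega_d = [\cM_d]$, combined with Property \ref{th:properties}(i), at $z = -1$.

\begin{lemma} \label{th:at-one}
Write $\epsilon = 1-w$. The series $\tilde{Z} = \epsilon^\mu Z(\epsilon q,w) \epsilon^{-\mu}$ is regular at $w = 1$, and its value there is $L(q)$.
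\end{lemma}

\begin{proof}
Consider the $q^d$-term of $Z$, as a map $H_j \rightarrow H_k$. By Lemma \ref{th:dimension}, it vanishes unless $d+k-j \geq 1$. Its pole at $w = 1$ comes from
\[
\textstyle (1-we^{\psi_1})^{-1} = \sum_m w^m (e^{\psi_1}-1)^m \epsilon^{-m-1}.
\]
By the same Lemma, only $m+1 \leq d+k-j$ contribute. When equality holds, the only contribution is that of $[\cM_d] \cap \psi_1^m$. Passing to $\tilde{Z}$ multiplies our term by $\epsilon^{d+k-j}$.
\end{proof}

\subsection{$P$-fold covers}
Let $\zeta$ have prime order $p$. Set $w = \zeta e^z$ and $v = -pz$. Let $\alpha_0(x) \in \bC[[x,z]]$ be the solution of
\begin{equation} \label{eq:gamma}
\alpha_0(0) = 0, \quad
\alpha_0(x) - \alpha_0(x+v) = \log\Big( \frac{1-e^{-px}}{p(1-e^{-x})} \prod_{j=1}^{p-1} \frac{1-w^j}{1-w^je^{-x}} \Big).
\end{equation}
(It exists because the right hand side vanishes at $z = 0$.) Define $\Gamma = \exp \sum_i \alpha_0(vx_i)$, where the $x_i$ are the Chern roots of $TM$.

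\begin{lemma} \label{th:covers}
Modulo $q^{p^2}$, a basis of $\cT(\Omega^\zeta)$ is given by the columns of
\begin{equation} \label{eq:covers}
v^{-\mu}\, \Gamma \sum_{e \geq 0} (pv)^e L_e\Big( \frac{q^p}{v \prod_{j=1}^{p-1} (1-w^j)} \Big)\, v^{\mu}.
\end{equation}
\end{lemma}

\begin{proof}
We work on $\cI^\zeta_{pd}$ for $d<p$, and write $g = g_0h$ as before. With $\cF = f^*TM - \omega_\pi(x_1+x_2)^{-1}$, the deformation theory of nodal curves gives
\[
\Theta_{pd} = R\pi_*\cF - \cF|_{x_2} + \Theta^{\mathrm{br}}.
\]
Here, $\Theta^{\mathrm{br}}$ is the $K$-theoretic pushforward of the line of smoothing parameters, from the space of nodes which do not join two components of the chain.

Take $\gamma = g_0^ih^k$ with $p \nmid i$, and write $\eta = \zeta^i$. The fixed points of $\gamma$ on $\Sigma$ are $x_1$, $x_2$, and the nodes of the chain. At each of them $\cF$ restricts to $TM - 1$, with trivial action. We apply the Lefschetz fixed point formula \cite{bfq} to the universal curve, which is permitted by Property \ref{th:properties}(v). It gives $\ch_\gamma(\Theta^{\mathrm{br}}) = 0$ and, with $y = \ch(TM-1)$,
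\[
\ch_\gamma(R\pi_*\cF) = \frac{\ev_1^*y}{1-\eta^{-1}e^{\psi_1}} + \frac{\ev_2^*y}{1-\eta e^{\psi_2}} + \sum_l \iota_{l*} \frac{y\,(1-e^{\psi'+\psi''})}{(-\psi'-\psi'')(1-\eta e^{\psi'})(1-\eta^{-1}e^{\psi''})}.
\]
Using the identity $\frac{1-ab}{(1-a)(1-b)} = \frac{1}{1-b} - \frac{1}{1-a^{-1}}$, one rewrites this as
\begin{equation} \label{eq:trace}
\ch_\gamma(\Theta_{pd}) = \delta\Big( \frac{y}{1-\eta^{-1}e^z} \Big) = \sum_{j=0}^{p-1} \eta^{-j}\, \delta\Big( \frac{e^{jz}-1}{1-e^{pz}}\, y \Big).
\end{equation}
Let $\Theta_{j,\chi}$ be the part of $\Theta_{pd}$ on which $g_0$ acts by $\zeta^{-j}$, and $h$ by $\chi$. Since \eqref{eq:trace} holds for all $k$ and all $\eta \neq 1$, the difference $\ch(\Theta_{j,\chi}) - \ch(\Theta_{0,\chi})$ vanishes for $\chi \neq 1$, and equals $\delta\big(\frac{e^{jz}-1}{1-e^{pz}}\,y\big)$ for $\chi = 1$. As $\delta$ preserves degrees, this determines every additive characteristic class of $\Theta_{j,\chi} - \Theta_{0,\chi}$. The $g_0$-invariant part $\sum_\chi \Theta_{0,\chi}$ is the pullback of $\Theta_d$ under \eqref{eq:quotient}, because the map of stacks of domains is logarithmically \'etale. We conclude that
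\begin{equation} \label{eq:todd-comparison}
\Td_g(\Theta_{pd}) = \Td_g\big(\Theta_d \otimes \bC[\bZ/p]\big)\, e^{\delta\rho}.
\end{equation}
Here, $\rho(-z)$ is the additive class of $TM-1$ associated to the series
\[
\alpha(x) = -\sum_{j=1}^{p-1} \frac{e^{-jz\partial_x}-1}{1-e^{-pz\partial_x}} \log(1-\zeta^je^{-x}).
\]
That series satisfies $\alpha(x) - \alpha(x+v) = \log \prod_j \frac{1-\zeta^je^{-x}}{1-w^je^{-x}}$. Comparing with \eqref{eq:gamma} gives
\[
\textstyle \alpha(x) = \alpha(0) - (x/v)\log(c) + \alpha_0(x), \qquad c = p/\prod_{j=1}^{p-1}(1-w^j) \in 1 + z\bC[[z]].
\]
Hence $e^{\rho(-z)}$ equals $v^{-\mu}\Gamma v^\mu\, c^{-c_1(M)/v}$, up to an invertible scalar in $\bC[[z]]$.

Set $\Omega' = \Omega^\zeta \cap e^{-\delta\rho}$. A line in $\Theta_d$, with $h$-eigenvalue $\chi$, contributes to the first factor in \eqref{eq:todd-comparison} by $x/(1-e^{-px})$ if $\chi = 1$, and by $1/(1-\chi^{-p}e^{-px})$ otherwise. So that factor is obtained from $\Td_{h^p}(\Theta_d)$ by multiplying the degree $2i$ part with $p^{i-k}$, where $k$ is the rank of the $h$-invariant part of $\Theta_d$. The dimension of $[\cI^1_d]$ is $k+n-1$, and $h \mapsto h^p$ merely permutes the parts of $\cI_d^1$. By Property \ref{th:properties}(iv), the class on $\cI_{pd}^\zeta$ underlying $\Omega'_{pd}$ therefore pushes forward to $\sum_e p^{e-d-1}\Omega^1_{d,e}$ on $\cM_d$. Moreover, $1/(-z-\psi_1)$ is the pullback of $p/(v-\psi_1)$. Counting degrees gives, for $x \in H$,
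\begin{equation} \label{eq:untwisted}
\textstyle x + W_{\Omega'}x = v^{-\mu} \sum_e (pv)^e L_e(q^p/pv)\, v^\mu x \quad \text{mod } q^{p^2}.
\end{equation}

By Lemma \ref{th:lattice}(i), $\cT(\Omega^\zeta) = e^{\rho(-z)}\cT(\Omega')$. Since $\log(c)/v \in \bC[[z]]$, part (ii) of that Lemma shows that $\cT(\Omega')$ is invariant under $c^{(c_1(M) - zq\partial_q)/v}$. Multiplication by $c^{-c_1(M)/v}$ therefore has the same effect on $\cT(\Omega')$ as the substitution $q^p \mapsto cq^p$. Making that substitution in \eqref{eq:untwisted}, and multiplying by $v^{-\mu}\Gamma v^\mu$, gives \eqref{eq:covers}.
\end{proof}

\subsection{Proof of Proposition \ref{th:frobenius}\label{subsec:proof-frobenius}}
We work modulo $q^{Cp}$, with $p$ large compared to $C$ and $M$. Let $R$ be the localization of $\bZ[w]$ at the maximal ideal $(p,\epsilon)$. Write $\xi = 1 + w + \cdots + w^{p-1}$. Setting $w = 1$ gives a map $R \rightarrow \bZ_{(p)}$, which takes $\xi$ to $p$. Setting $w = \zeta e^z$ embeds $R$ into $\bC[[z]]$, where $\epsilon$ becomes a unit and $\xi$ a uniformizer. Since $\xi$ generates the kernel of $R \rightarrow \bC$, $w \mapsto \zeta$, we have
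\begin{equation} \label{eq:intersection}
R[1/\xi] \cap \bC[[z]] = R.
\end{equation}

For large $p$, the Todd class of $M$ is $p$-integral, and the Chern character is an isomorphism over $\bZ_{(p)}$. Property \ref{th:properties}(ii) then shows that the Taylor coefficients of $Z$ at $w = 0$ are $p$-integral. All cyclotomic polynomials of order $<p^2$ are units in $R$, except for those of orders $1$ and $p$. Hence $Z$ has coefficients in $R[1/\epsilon\xi]$. By Lemma \ref{th:at-one}, $\tilde{Z}$ has coefficients in $R[1/\xi]$. So does its inverse, because $\tilde{Z} = I + O(q)$.

Write $v = -\log(1-\epsilon\xi) = \epsilon\xi\nu$, where $\nu = 1 + \epsilon\xi/2 + \cdots$. Write $\sigma = \prod_{j=1}^{p-1} \frac{1-w^j}{1-w} \in R^\times$. The rescaling from Lemma \ref{th:at-one} turns \eqref{eq:covers} into
\begin{equation} \label{eq:model}
X = (\xi\nu)^{-\mu}\, \Gamma \sum_e (p\epsilon\xi\nu)^e L_e\Big( \frac{q^p}{\xi\nu\sigma} \Big)\, (\xi\nu)^{\mu}.
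\end{equation}
By Lemmas \ref{th:expansion} and \ref{th:covers}, the columns of $\tilde{Z}$ and of $X$ are bases of the same module. Thus, $\tilde{Z}^{-1}X$ has coefficients in $\bC[[z]]$.

Next, we approximate $X$ by something defined over $R[1/\xi]$. Set $a = 2(n+C)$, and suppose that $p>a+1$. Modulo $z^a$, $\nu$ agrees with its truncation $\nu^\flat \in 1 + \epsilon\xi R$. Now put $x = vy$ in \eqref{eq:gamma}. Each $1-w^j$ is $\epsilon$ times a unit of $R$, and $v = \epsilon\xi\nu$. So modulo $z^a$, the right hand side is a polynomial in $y$ of degree $<a$, with coefficients in $R$. Solving the difference equation divides only by primes $\leq a$, so $\alpha_0(vy)$ also has coefficients in $R$ modulo $z^a$. It follows that $\Gamma$ agrees modulo $z^a$ with some $\Gamma^\flat \in H^{\mathrm{even}}(M;R)$ whose degree zero part is $1$. Finally, only finitely many coefficients of the $L_e$ enter into \eqref{eq:model}. They are rational and independent of $p$, hence $p$-integral for large $p$.

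Let $X^\flat$ be the result of replacing $(\nu,\Gamma)$ by $(\nu^\flat,\Gamma^\flat)$ in \eqref{eq:model}. It has coefficients in $R[1/\xi]$. We have $X^\flat - X = O(z^{a-n-C})$ and $X^{-1} = O(z^{-n-C})$, so $X^{-1}X^\flat$ has coefficients in $\bC[[z]]$. By \eqref{eq:intersection}, $\tilde{Z}^{-1}X^\flat$ has coefficients in $R$. Setting $w = 1$, we find that
\begin{equation}
\Phi_p = L(q)^{-1}\, p^{-\mu}\, \Gamma^\flat_{w=1}\, L(q^p/p!)\, p^{\mu}
\end{equation}
has coefficients in $\bZ_{(p)}$. Its constant term is unipotent, so it is invertible. Equation \eqref{eq:frobenius} follows from \eqref{eq:qde}, because $\Gamma^\flat$ commutes with $c_1(M)$, and
\[
c_1(M)\, p^{-\mu} = p^{1-\mu}\, c_1(M), \qquad p^{1-\mu}\, K(q^p/p!)\, p^{\mu} = K(q').
\]
This completes the proof. \qed

\section{Strictness of the monodromy\label{sec:strictness}}
The aim of this section is Proposition \ref{th:strict}. The idea is that Proposition \ref{th:frobenius} gives two descriptions of one lattice with connection. Modulo $p$, its residue is the nilpotent part of the monodromy in the first description, and the associated graded of that nilpotent part in the second. This is patterned on the strictness of morphisms of Fontaine-Laffaille modules \cite{faltings}.

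\subsection{Statement}
We work over a number field $\Bbbk$ containing the eigenvalues of $K$, and write $r = \dim H$. Fix an eigenvalue $\lambda$. From now on, we replace $K(q)$ by $K(q) - \lambda q$ without changing notation, so that $K$ is nilpotent on $H^\lambda$. Set $\nabla = q\partial_q + K(q)$.

By the splitting lemma (see e.g.\ \cite[Lemma 4.2]{ps26}), the generalized eigenspace decomposition of $K$ lifts uniquely to a decomposition of $q^{-\mu}H[[q^{-1}]]$ which is invariant under $q^{-1}\nabla$. Let $G_0$ be the summand corresponding to $H^\lambda$. Set $G_m = q^mG_0$ and $G = \bigcup_m G_m$. Then $G_0/G_{-1} = H^\lambda$, and $q^{-1}\nabla$ acts on that quotient as $K$.

By Theorem \ref{th:chen}, $G$ is the completion (as $\beta \rightarrow -\infty$) of $\bigoplus_{\beta \in \bQ} C_\beta$. Here, $C_\beta$ is the finite-dimensional space on which $N = \nabla - \beta$ is nilpotent, and $qC_\beta = C_{\beta+1}$. Write $V_{\leq\beta}$ and $V_{<\beta}$ for the corresponding partial products. Define an increasing filtration by taking leading terms:
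\begin{equation} \label{eq:hodge}
F_mC_\beta = \im\big( G_m \cap V_{\leq\beta} \longrightarrow C_\beta \big).
\end{equation}
We have $qF_mC_\beta = F_{m+1}C_{\beta+1}$ and $NF_mC_\beta \subset F_{m+1}C_\beta$. So $N$ induces an endomorphism $\gr(N)$ of $\gr^FC_\beta$, of degree $1$.

Choose a rational number $0<\kappa<1$ with $C_\kappa = 0$. This excludes only finitely many values.

\begin{proposition} \label{th:strict}
(i) On each $C_\beta$, the maps $N$ and $\gr(N)$ have the same Jordan form.

(ii) For each $m \in \bZ$, we have $\sum_{\kappa-1<\beta<\kappa} \dim \gr^F_mC_\beta \leq \dim H_m$.
\end{proposition}

\subsection{The Fourier-Laplace transform}
On $H[q^{\pm 1}]$, consider the operator $t = q^{-1}(\nabla - \kappa)$. It satisfies
\begin{equation} \label{eq:weyl}
[t,q] = 1, \quad \nabla t = t(\nabla-1), \quad q^lt^l = (\nabla-\kappa)(\nabla-\kappa-1) \cdots (\nabla - \kappa - l+1).
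\end{equation}
Set $\cG_m = q^{m-\mu}H[q^{-1}]$. For $x \in H$,
\begin{equation} \label{eq:t-action}
t(q^{m-\mu}x) = q^{m-\mu}Kx + q^{m-1-\mu}(m-\mu-\kappa)x.
\end{equation}
Since $m-\mu-\kappa$ is always invertible, $\cG_m$ is a free $\Bbbk[t]$-module generated by $q^{m-\mu}H$. Moreover, $t$ acts on $\cG_m/\cG_{m-1} = H$ by $K$. Set $\hat\cG_m = \Bbbk[[t]] \otimes_{\Bbbk[t]} \cG_m$ and $\hat\cG = \bigcup_m \hat\cG_m$. Then $\cV = \hat\cG[1/t]$ is a $\Bbbk((t))$-vector space of dimension $r$, on which $\nabla$ is a connection in the direction $-t\partial_t$.

Because $t$ is topologically nilpotent on $G_m$, the projection $H[q^{\pm 1}] \rightarrow G$ extends to $\hat\cG$. It induces isomorphisms $\hat\cG_m/\hat\cG_{m-1} \cong H^\lambda \cong G_m/G_{m-1}$. By completeness, it maps $\hat\cG_m$ onto $G_m$, with kernel $\cS = \bigcap_m \hat\cG_m$. That kernel is a finitely generated $\Bbbk[[t]]$-module which is invariant under $q$. By the first relation in \eqref{eq:weyl}, it has a basis annihilated by $q$. On that basis, $\nabla = \kappa-1$. On $G$, the maps $t: C_\beta \rightarrow C_{\beta-1}$ are isomorphisms, by our choice of $\kappa$. So $\cV$ is an extension of two regular singular connections, whose exponents are distinct modulo $\bZ$. Separating generalized eigenspaces of $\nabla$ gives
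\begin{equation} \label{eq:stationary-phase}
\cV = G \oplus \cS[1/t], \qquad \hat\cG_m = G_m \oplus \cS.
\end{equation}
Extend the notation $C_\beta$, $N$, $V_{\leq \beta}$, $V_{<\beta}$ to $\cV$; this adds new pieces for $\beta \in \kappa+\bZ$. The $\Bbbk[[t]]$-lattice
\begin{equation}
\Lambda = V_{<\kappa}\cV = V_{<\kappa}G \oplus \cS
\end{equation}
is invariant under $\nabla$, and $\Lambda/t\Lambda = \bigoplus_{\kappa-1 \leq \beta<\kappa} C_\beta$. We have
\begin{equation} \label{eq:generation}
\textstyle \Bbbk[[t]] \cdot H[q] = \hat\cG = \sum_{l \geq 0} q^l\Lambda.
\end{equation}

Let $H[q]_m$ be the sum of the $q^iH_j$ with $i \geq 0$ and $i+j \leq m$. Both $q$ and $\nabla$ take it to $H[q]_{m+1}$. Set
\begin{equation}
P_m = \Bbbk[[t]] \cdot H[q]_m, \qquad F_m\cV = \Bbbk((t)) \cdot H[q]_m.
\end{equation}
For $m \geq n$, we have $P_m = \hat\cG_m$ and $F_m\cV = \cV$.

\begin{lemma} \label{th:presentation}
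(i) As a $\Bbbk[t]$-module, $H[q^{\pm 1}]$ is generated by the vector space $H[q]$, subject only to the relations $t(qx) = (\nabla+1-\kappa)x$ for $x \in H[q]$.

(ii) $\dim \gr^F_m\cV = \dim H_m$.
\end{lemma}

\begin{proof}
(i) The relations are the instances of \eqref{eq:t-action} which involve $t$ only on $qH[q]$. For $m \geq n$, they allow one to express all of $H[q]_m$ through $q^{m-\mu}H$, by descending induction. That space generates $\cG_m$ freely.

(ii) The relations show that $qH[q]_{m-1} \subset t^{-1}H[q]_m$ inside $\cV$. By Nakayama's Lemma over $\Bbbk[t^{-1}]_{(t^{-1})}$, the space $F_m\cV$ is spanned by $H_0 \oplus \cdots \oplus H_m$. Taking $m = n$ shows that a basis of $H$ remains linearly independent in $\cV$.
\end{proof}

Here is the form in which we will prove our result. Part (ii) has the shape of Saito's formula for the Hodge filtration of a minimal extension \cite[Section 3.2]{saito88}.

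\begin{proposition} \label{th:regular}
(i) For $\kappa-1 \leq \beta<\kappa$, let $\bar{F}_mC_\beta$ be the image of $F_m\cV \cap V_{\leq\beta}$ in $C_\beta$. Then $N$ has the same Jordan form as the degree $1$ endomorphism which it induces on $\gr^{\bar{F}}C_\beta$.

(ii) $P_m = \sum_{l \geq 0} q^l(\Lambda \cap F_{m-l}\cV)$ for all $m$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{th:strict}, assuming Proposition \ref{th:regular}]
By Lemma \ref{th:presentation}(ii), the dimensions of $\gr_m^{\bar{F}}C_\beta$ for $\kappa-1 \leq \beta<\kappa$ add up to $\dim H_m$. It is therefore enough to show that $F = \bar{F}$ on $C_\beta$, for $\kappa-1<\beta<\kappa$.

Take $m \geq n$ and $i \geq 0$. By \eqref{eq:stationary-phase}, $F_mC_{\beta+i}$ consists of the leading terms of elements $x \in P_m \cap V_{\leq\beta+i}$. Write such an element as $x = \sum_{l \leq k} q^lx_l$, with $x_l \in \Lambda \cap F_{m-l}\cV$. If $k>i$, then $q^kx_k \in V_{<\kappa+k-1}$, so the $G$-component of $x_k$ lies in $V_{<\kappa-1}$. It follows that $qx_k \in \Lambda \cap F_{m-k+1}\cV$, and this term can be absorbed into $x_{k-1}$. We may thus assume $k = i$. Then $x_i \in V_{\leq\beta}$, and $x$ has the same leading term as $q^ix_i$. Conversely, every $x_i \in V_{\leq\beta} \cap F_{m-i}\cV$ can occur. Hence $q^iF_{m-i}C_\beta = F_mC_{\beta+i} = q^i\bar{F}_{m-i}C_\beta$.
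\end{proof}

\subsection{The Frobenius antecedent}
Choose a basis of $\Lambda$ which consists of elements of $H[q^{\pm 1}]$, and whose reduction modulo $t$ is a union of bases of the $C_\beta$. This is possible because $\cG_m$ is dense in $\hat\cG_m$. In that basis, the matrix of $\nabla$ and the coordinates of elements of $H$ are rational functions of $t$. Each basis element is a $\Bbbk[t]$-linear combination of elements of $H[q]$. Conversely, each element of $H$ is a sum $\sum_l q^lx_l$, where the $x_l \in \Lambda$ have rational functions as coordinates: start with \eqref{eq:generation}, truncate the $x_l$ with $l>0$ at high order, and put the error into $x_0$.

We will use large primes $p$ for which there is an embedding $\Bbbk \subset \bQ_p$, and such that $(p-1)\beta \in \bZ$ whenever $C_\beta \neq 0$ in $\cV$, as well as $(p-1)\kappa \in \bZ$. There are infinitely many of those. The finitely many rational functions just mentioned have $p$-integral Laurent expansions. So our basis defines $\Lambda_p = \bZ_p[[t]]^r$ and $\cV_p = \Lambda_p[1/t]$, with actions of $\nabla$ and of $q = (\nabla-\kappa)t^{-1}$. There is a compatible map $H[q] \rightarrow \cV_p$, where $H$ now has $\bZ_p$-coefficients. We have
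\begin{equation} \label{eq:p-generation}
\textstyle \bZ_p[[t]] \cdot H[q] = \sum_{l \geq 0} q^l\Lambda_p,
\end{equation}
since each side is invariant under $q$ and $\bZ_p[[t]]$, and contains the generators of the other.

Proposition \ref{th:frobenius} remains true over $\bZ_p$ after our subtraction of $\lambda q$: one multiplies $\Phi_p$ by $\exp(q - q^p/p!)^\lambda$. That series is $p$-integral modulo $q^{p^2}$, by Wilson's theorem and the integrality of the Artin-Hasse exponential. We choose one $\Phi_p$ for each $p$, in such a way that $C = C(p) < p$ goes to infinity with $p$.

\begin{lemma} \label{th:nilpotent}
For large $p$, we have $q^{pr}\cV_p \subset p\cV_p$.
\end{lemma}

\begin{proof}
(Compare \cite[Corollary 1.8]{ps26}.) Work modulo $p$, and let $f$ be the characteristic polynomial of $K$. The $p$-curvature $\nabla^p - \nabla = q^pt^p$ is a $q$-linear endomorphism of $H[q]$. By \eqref{eq:frobenius}, it is conjugate modulo $q^{(r+1)p}$ to
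\[
K(q')^p - K(q') = -K(q') = q^p\, (q')^{-\mu}K(q')^{\mu}.
\]
Hence $q^{pr}f(t^p)$, which is a homogeneous polynomial in $q^p$ and the $p$-curvature, vanishes modulo $q^{(r+1)p}$. It takes $H$ to $H[q]_{pr+n}$, so for $p>n$ it vanishes on $H[q]$. On $\cV_p/p$, that operator is $\bF_p((t))$-linear, and the image of $H[q]$ spans. Since $f(t^p)$ is invertible there, we get $q^{pr} = 0$.
\end{proof}

For the rest of this subsection, fix $a \geq 1$, take $p$ large, and reduce everything modulo $p^a$. By Lemma \ref{th:nilpotent}, $\nabla^p - \nabla$ is nilpotent on $\cV_p$. So there are projections $\Pi_l$, for $l \in \bF_p$, to the parts where $\nabla - l$ is nilpotent. They are polynomials in $\nabla$, and satisfy $\Pi_0t^l = t^l\Pi_l$. Write $s = t^p$. The map $H[q] \rightarrow \cV_p$ factors through $H[q]/q^{pra}$. Hence, $\Phi_p$ induces a $q'$-linear map
\begin{equation} \label{eq:phi}
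\phi_p: H[q'] \longrightarrow \Pi_0\cV_p, \qquad \nabla \circ \phi_p = \phi_p \circ (pq'\partial_{q'} + K(q')).
\end{equation}
The same equation \eqref{eq:frobenius} shows that, for $0 \leq l<p$, the image of $H[q]$ under $\Pi_l$ is $q^l\,\im(\phi_p)$. Set
\begin{equation}
\Lambda_p' = \Pi_0\, t^{-l_0}\Lambda_p, \qquad l_0 = (p-1)\kappa.
\end{equation}
This is a logarithmic version of the Frobenius antecedent of \cite{cd}. It is compatible with changing $a$, so it also makes sense over $\bZ_p[[s]]$.

\begin{lemma} \label{th:antecedent}
(i) $\Lambda'_p$ is free of rank $r$ over $\bZ_p[[s]]$. In a suitable basis, the action of $\nabla$ on $\Lambda'_p/s\Lambda'_p$ is block upper triangular. The diagonal blocks are the matrices $p\beta + N|C_\beta$, for $\kappa-1 \leq \beta<\kappa$ in increasing order.

(ii) $\bZ_p[[s]] \cdot \im(\phi_p) = \sum_{i \geq 0} (q')^i\Lambda'_p$.
\end{lemma}

\begin{proof}
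(i) $\Lambda'_p$ is a direct summand of a finite free module over a local ring, hence free. The quotient $t^{-l_0}\Lambda_p/t^{p-l_0}\Lambda_p$ has an increasing $\nabla$-invariant filtration, ordered by the numbers $\beta+l_0-l$, where $\kappa-1 \leq \beta<\kappa$ and $0 \leq l<p$. On the graded pieces, $\nabla$ acts by $\beta+l_0-l + N|C_\beta$. The projection $\Pi_0$ keeps those pieces where $\beta+l_0-l \equiv 0$ mod $p$. For each $\beta$, this happens exactly once, namely for $l = (p-1)(\kappa-\beta)$; and then $\beta+l_0-l = p\beta$.

(ii) We apply $\Pi_0$ to \eqref{eq:p-generation}. The left hand side becomes $\sum_{l<p} \bZ_p[[s]]\, t^lq^l\, \im(\phi_p)$. This equals $\bZ_p[[s]] \cdot \im(\phi_p)$, since $t^lq^l$ is a polynomial in $\nabla$.

For the right hand side, use \eqref{eq:weyl} to write $q^l = \prod_{0 \leq j<l}(\nabla-\kappa-j)\,t^{-l}$. For $j<p$, each factor is invertible on any $\nabla$-invariant submodule of $\Pi_0\cV_p$, except for the factor with $j = l_0$, which is $\nabla - p\kappa$. If $l \leq l_0$, it follows that $\Pi_0q^l\Lambda_p = \Pi_0t^{-l}\Lambda_p \subset \Lambda'_p$, with equality for $l = l_0$. If $l_0<l<p$, we get
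\[
\Pi_0q^l\Lambda_p = (\nabla - p\kappa)\Pi_0t^{-l}\Lambda_p = q^p\,\Pi_0t^{p-l}\Lambda_p \subset q'\Lambda'_p.
\]
Since $q^p$ commutes with $\Pi_0$, this accounts for all $l$.
\end{proof}

We record two more facts about $\Pi_0\cV_p = \Lambda_p'[1/s]$. First, $\nabla$ is linear and nilpotent on its mod $p$ reduction, so $\nabla^r \equiv 0$ mod $p$. Secondly, by \eqref{eq:weyl},
\begin{equation} \label{eq:q-prime}
q' = \gamma_p(\nabla)\,(\nabla - p\kappa)\,s^{-1}, \quad \text{where } \gamma_p \in \bZ_p[y], \;\; \gamma_p(y) \equiv 1 - y^{p-1} \text{ mod } p.
\end{equation}

\subsection{The limit $p \rightarrow \infty$}
Fix a non-principal ultrafilter on our set of primes. Let $\cO$ be the inverse limit, over $a$, of the ultraproducts of the rings $\bZ/p^a$. Any family of elements of $\bZ_p$ determines an element of $\cO$, which we call its limit. The ring $\cO$ is a complete discrete valuation ring containing $\Bbbk$, with uniformizer $\varpi = \lim p$. We can therefore write $\cO = \Bbbk'[[\varpi]]$, for some field $\Bbbk' \supset \Bbbk$.

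Take a family of Laurent series in $s$ whose pole orders modulo $p^a$ are bounded independently of $p$, for each $a$. It has a coefficientwise limit in $\cR = \Bbbk'((s))[[\varpi]]$. Such limits respect sums, products and $\partial_s$. Modulo any $\varpi^a$, every element of $\cR$ arises in this way.

\begin{proof}[Proof of Proposition \ref{th:regular}]
{\em Step 1: taking the limit.} In the basis from Lemma \ref{th:antecedent}(i), $\nabla$ is $-ps\partial_s$ plus a matrix over $\bZ_p[[s]]$. In the limit, we get an operator $\nabla'$ with leading part $-\varpi s\partial_s$, acting on
\[
\Lambda' = \cO[[s]]^r \subset \cV' = \cR^r.
\]
Its action on $\Lambda'/s\Lambda'$ is block triangular, with diagonal blocks $\varpi\beta + N|C_\beta$. Since $(\nabla')^r \equiv 0$ mod $\varpi$, power series in $\nabla'$ act on $\Lambda'$ and $\cV'$. Modulo $p^a$, only the terms of degree $<ra$ in $\gamma_p$ matter. So the operators \eqref{eq:q-prime} have the limit
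\[
q' = \gamma(\nabla')\,\hat{q}, \quad \text{where } \hat{q} = (\nabla' - \varpi\kappa)s^{-1} \text{ and } \gamma \in 1 + \varpi\cO[[y]].
\]
Again modulo $p^a$, we have $(q')^{ra} = 0$. Hence, both sides of Lemma \ref{th:antecedent}(ii) are sums of a bounded number of terms, with poles of order $<ra$. It follows that the $\phi_p$ have a limit $\phi: H \otimes \cO[q'] \rightarrow \cV'$, and that the equality in Lemma \ref{th:antecedent}(ii) persists in the limit, modulo every power of $\varpi$.

We can remove the factor $\gamma$. Because $\log\gamma$ is divisible by $\varpi$, and $\bQ \subset \cO$, the formula
\[
\log \eta(y) = \int_0^y \frac{\varpi\partial_y}{1-e^{-\varpi\partial_y}} \big( \varpi^{-1}\log\gamma \big)\, dy
\]
defines a unit $\eta \in \cO[[y]]$, with $\eta(y) = \gamma(y)\eta(y-\varpi)$. This means that $q'\,\eta(\nabla') = \eta(\nabla')\,\hat{q}$. So $\hat\phi = \eta(\nabla')^{-1}\phi$ intertwines $q'$ with $\hat{q}$, and $\varpi q'\partial_{q'} + K(q')$ with $\nabla'$. Modulo $\varpi^a$, the operators $\eta(\nabla')^{\pm 1}$ preserve every $\nabla'$-invariant $\cO$-submodule. Therefore
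\begin{equation} \label{eq:limit-generation}
\textstyle \cO[[s]] \cdot \im(\hat\phi) = \sum_{l \geq 0} \hat{q}^{\,l}\Lambda' \quad \text{in } \cV'/\varpi^a, \text{ for all $a$.}
\end{equation}

{\em Step 2: identifying $\cV'$.} Define a map $H[q] \rightarrow \cV'[1/\varpi]$ by
\[
q^ix \longmapsto \varpi^{-i-j}\,\hat\phi\big((q')^ix\big), \qquad x \in H_j.
\]
By homogeneity of $K(q)$, this intertwines $\nabla$ with $\nabla'/\varpi$, and $q$ with $\hat{q}/\varpi = (\nabla'/\varpi - \kappa)s^{-1}$. So the relations from Lemma \ref{th:presentation}(i) hold in the target, with $t = s$. We obtain a linear map $\cV \otimes_{\Bbbk((t))} \cR[1/\varpi] \rightarrow \cV'[1/\varpi]$, compatible with the connections. By \eqref{eq:limit-generation} and Nakayama's Lemma, $\im(\hat\phi)$ spans $\cV'$ over $\cR$. Our map is therefore onto, and hence an isomorphism. We use it as an identification, so that
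\begin{equation} \label{eq:rees}
\textstyle \nabla' = \varpi\nabla, \quad \hat{q} = \varpi q, \quad \im(\hat\phi) = \sum_m \varpi^m\cO \cdot H[q]_m, \quad \cV' = \sum_{m=0}^n \varpi^m\cR \cdot F_m\cV.
\end{equation}

{\em Step 3: identifying $\Lambda'$.} Consider $\Lambda'' = \Lambda'[1/\varpi] \cap (\cV \otimes \cR)$. It is invariant under $\nabla$. It lies between $\Lambda'$ and $\varpi^{-n}\Lambda'$, hence is finitely generated over $\cO[[s]]$. The quotient $\Lambda''/\varpi\Lambda''$ embeds into $\cV \otimes \Bbbk'((s))$, so it is free over $\Bbbk'[[s]]$. It follows that $\Lambda''$ is free of rank $r$, and that a basis of it is also an $\cR$-basis of $\cV \otimes \cR$. By Step 1, the eigenvalues of $\nabla$ on $\Lambda''/s\Lambda''$ are rational numbers in $[\kappa-1,\kappa)$.

The lattice $\Lambda \otimes \cO[[s]]$ has the same properties, and we claim that the two agree. Take a transition matrix between their bases, in either direction. Reduce it modulo $\varpi^a$, and suppose that its lowest term is $Qs^l$ with $l<0$. Compatibility with $\nabla$ gives $lQ = B_1Q - QB_2$, where $B_1$ and $B_2$ are the two residues. But the eigenvalues of $Q \mapsto lQ - B_1Q + QB_2$ are nonzero rational numbers, so this map is invertible over $\cO$, and $Q = 0$. Hence the transition matrix has no pole, which proves the claim. Since $\Lambda' = \Lambda'[1/\varpi] \cap \cV'$, we obtain
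\begin{equation} \label{eq:lambda-prime}
\textstyle \Lambda' = (\Lambda \otimes \cO[[s]]) \cap \cV' = \sum_m \varpi^m\cO[[s]] \cdot (\Lambda \cap F_m\cV).
\end{equation}

{\em Step 4: comparing residues.} Choose a basis of $\Lambda/t\Lambda$ which is adapted to the two filtrations given by $V_{\leq\beta}$ and by $\Lambda \cap F_m\cV$. Lift it to a basis $(e_i)$ of $\Lambda$ adapted to the same filtrations, and write $(\beta_i,m_i)$ for the levels of $e_i$. By \eqref{eq:lambda-prime}, the elements $\varpi^{m_i}e_i$ form a basis of $\Lambda'$. Those with $\beta_i \leq \beta$ span a direct summand of $\Lambda'/s\Lambda'$. After inverting $\varpi$, that summand becomes the sum of the generalized eigenspaces of $\nabla$ with eigenvalues $\leq \beta$. These two properties also characterize the corresponding step of the block triangular structure from Step 1.

We thus have two descriptions of the action of $\nabla' - \varpi\beta$ on the same graded piece. In Step 1, its matrix is that of $N|C_\beta$. In the basis $\varpi^{m_i}e_i$, $\beta_i = \beta$, it is the matrix of $\varpi N$, which reduces modulo $\varpi$ to the map induced by $N$ on $\gr^{\bar{F}}C_\beta$. So those two nilpotent maps are conjugate over $\Bbbk'$. This proves (i).

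{\em Step 5: comparing filtrations.} Write $P'_m$ for the right hand side of (ii). By the first relation in \eqref{eq:weyl}, these are finitely generated $\Bbbk[[t]]$-modules, and they increase with $m$. Inserting \eqref{eq:rees} and \eqref{eq:lambda-prime} into \eqref{eq:limit-generation} gives
\[
\textstyle \sum_m \varpi^m\cO[[s]] \cdot P_m = \sum_m \varpi^m\cO[[s]] \cdot P'_m \quad \text{in } (\cV \otimes \cR)/\varpi^a.
\]
Take $a>m$, and extract the coefficient of $\varpi^m$. This shows that $\Bbbk'[[s]] \cdot P_m = \Bbbk'[[s]] \cdot P'_m$. By faithful flatness, $P_m = P'_m$.
\end{proof}

\section{The normal form\label{sec:normal-form}}
It remains to convert Proposition \ref{th:strict} into the statements of Section \ref{subsec:new}. We follow M.~Saito's construction of a basis from an opposite filtration \cite{saito89}, and keep the notation of Section \ref{sec:strictness}.

\begin{lemma} \label{th:splitting}
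There are decompositions $C_\beta = \bigoplus_m C_{\beta,m}$ which split the filtration \eqref{eq:hodge}, such that $NC_{\beta,m} \subset C_{\beta,m+1}$ and $qC_{\beta,m} = C_{\beta+1,m+1}$.
\end{lemma}

\begin{proof}
We always have $\gr^F(\ker N^k) \subset \ker \gr(N)^k$. By Proposition \ref{th:strict}(i) the dimensions agree, so equality holds. Decompose $\gr^FC_\beta$ into Jordan chains with homogeneous generators. Lift the generator of each chain of length $k$ to an element $x \in \ker N^k$, of the same filtration level. The elements $N^jx$ form a basis, which defines the splitting. Do this for $0 \leq \beta<1$, and extend by powers of $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Set $U_m = \bigoplus_{\beta} \bigoplus_{k \geq m} C_{\beta,k}$. This is invariant under $\nabla$, and $qU_m = U_{m+1}$. In each $C_\beta$, the leading terms of $G_{m-1}$ and of $U_m$ are complementary. Moreover, $V_{\leq\beta} \subset G_{m-1}$ for $\beta \ll 0$. Hence $G = G_{m-1} \oplus U_m$, compatibly with the filtration $V_{\leq\beta}$. It follows that $G_0 \cap U_0$ projects isomorphically to both
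\[
\textstyle G_0/G_{-1} = H^\lambda \quad \text{and} \quad U_0/U_1 = \bigoplus_\beta C_{\beta,0}.
\]
Use this to identify those two spaces, and define $S$ to be $-\beta$ on $C_{\beta,0}$. Let $\theta: H^\lambda \rightarrow G_0 \cap U_0$ be the inverse of the projection. For $x \in C_{\beta,0}$, we have $\theta(x) \in x + (U_1 \cap V_{<\beta})$. In particular,
\begin{equation} \label{eq:canonical}
\{S \geq \alpha\} = \im\big( G_0 \cap V_{\leq -\alpha} \longrightarrow H^\lambda \big),
\end{equation}
which is the intrinsic description of $V^\alpha H^\lambda$.

For $x \in C_{\beta,0}$, the element $(\nabla-\beta)\theta(x)$ lies in $G_1 \cap U_1 = q\,\im(\theta)$. By looking at it modulo $G_0$, we find that
\begin{equation} \label{eq:good-basis}
\nabla\theta(x) = q\,\theta(Kx) - \theta(Sx).
\end{equation}
The same element lies in $V_{\leq\beta}$, with leading term $Nx$. Hence $Kx \in \bigoplus_{\beta' \leq \beta-1} C_{\beta',0}$, and its component in $C_{\beta-1,0}$ is $q^{-1}Nx$. This proves (ii), with $N_\lambda = q^{-1}N$.

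Now restore the term $\lambda q$, and take the sum of the maps $q^\mu\theta$ over all $\lambda$. The outcome is of the form $I + O(q^{-1})$. By \eqref{eq:good-basis}, it is the change of basis required in (i).

Finally, the $\alpha$-eigenspace of $S|H^\lambda$ is isomorphic to $\gr^F_jC_{j-\alpha}$, for any integer $j$. By Proposition \ref{th:strict}(ii), the interval $(j-\kappa,j+1-\kappa)$ contains at most $\dim H_j$ eigenvalues. The admissible values of $\kappa$ are dense in $(0,1)$, so this proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{th:exact}]
One can take $A_\lambda$ to be the action of $\nabla = \beta + N$ on $\bigoplus_{0 \leq \beta<1} C_\beta$. Multiplying each $C_{\beta,0}$ by $q^{-\lfloor\beta\rfloor}$ identifies $H^\lambda$ with that space. Under this identification, the semisimple part of $A_\lambda$ is $\lceil S \rceil - S$, and the nilpotent part is $N_\lambda$.
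\end{proof}

\begin{proof}[Proof of Corollary \ref{th:bounds}]
(i) By assumption, some product of $k-1$ homogeneous components of the nilpotent part of \eqref{eq:n-lambda} is nonzero. Its degree is at most $n$, by Theorem \ref{th:main}(iii). Suppose that $e$ of the factors are different from $N_\lambda$. Each of those has degree at least $1 + 1/m$, so $0 \leq e \leq m(n+1-k)$. The other $k-1-e$ factors form at most $e+1$ consecutive runs. Hence $N_\lambda^j \neq 0$ for some $j$ with $j+1 \geq k/(e+1)$.

(ii) A Jordan block of $N_\lambda$ of size $k$ occupies degrees $\alpha,\alpha+1,\dots,\alpha+k-1$ in $[0,n]$. The corresponding eigenvalue of $A_\lambda$ is $-\alpha$ modulo $\bZ$.
\end{proof}

\end{document}
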